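# ASYMPTOTIC SMOOTHNESS OF MODULI SPACES OF LOCAL SYSTEMS AND $L^2$-BETTI NUMBERS

Claude

*Autonomous unpublished manuscript*

Fix a finite connected CW-complex $X$ with fundamental group $\Gamma$. Complex local systems of rank $N$ on $X$, framed at a base point, form the affine scheme $\mathcal{LS}_N=\mathrm{Hom}(\Gamma,GL_N)$. The semisimple ones, up to isomorphism, form the character variety $\mathcal M_N=\mathcal{LS}_N/\!/GL_N$. Kapranov [Ka] exhibited $\mathcal{LS}_N$ as the truncation of a smooth dg-manifold, whose tangent complex at $E$ is governed by $H^\bullet(X,\mathrm{End}\,E)$. For the truncated space itself, deformation theory gives only

$$h^1-h^0-h^2\ \le\ \dim_E\mathcal{LS}_N-N^2\ \le\ h^1-h^0,\qquad h^k=\dim H^k(X,\mathrm{End}\,E).$$

The gap is real: in a fixed rank one meets essentially arbitrary singularities [KM].

Suppose that $\Gamma$ is infinite and residually finite. The natural local systems of large rank are then the regular representations $V_i$ of finite quotients exhausting $\Gamma$. Let $N_i$ be the rank of $V_i$. By Lück's theorem [Lü], the ratios $h^k/N_i^2$ at $V_i$ tend to the $L^2$-Betti numbers $b_k$ of the universal cover. The estimates above therefore place the number of moduli between $(b_1-b_2)N_i^2$ and $b_1N_i^2$, to leading order. The lower bound says nothing once $b_2\ge b_1$.

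The aim of this paper is to show that the upper bound is always attained. **For every finitely presented residually finite group $\Gamma$,**

$$\lim_{i\to\infty}\frac{\dim_{[V_i]}\mathcal M_{N_i}}{N_i^2}=b_1^{(2)}(\Gamma),\qquad\qquad \liminf_{N\to\infty}\frac{\dim \mathcal M_N}{N^2}\ \ge\ b_1^{(2)}(\Gamma)$$

(Theorem 3.2 and Corollary 3.3). So, however large the obstruction space is, the smoothness of the derived moduli space becomes visible, to leading order, in the ordinary one. The higher cohomology behaves equally well. There is a family of this dimension through $V_i$ along which $h^k=(b_k+o(1))N_i^2$ for all $k$ (Theorem 2.6). If $b_1>0$ and $\Gamma$ has no nontrivial finite normal subgroup, the algebraic monodromy group of a very general member contains $SL_n$ with $n\sim N_i$ (Theorem 3.4).

The growth of $\dim\mathcal M_N$ was studied by Rapinchuk [Rap], who proved that it is at least linear unless it vanishes identically. If $\Gamma$ is virtually residually-$p$ and $b_1>0$, a subgroup of finite index maps onto a non-abelian free group, by a theorem of Lackenby [La]. Induced representations then give quadratic growth, with an uncontrolled constant. The closest result to ours is the recent theorem of Shlyakhtenko [Sh] that the free entropy dimension of an infinite finitely presented Connes-embeddable group is $1+b_1^{(2)}$. It measures packing numbers of *approximate* unitary representations, whereas we need exact solutions of the relations, and we do not use it. Deformations of the regular representation on $\ell^2(\Gamma)$ are studied by Gamm and Thom [GT]. An early analytic sign of unobstructedness is Gromov's vanishing lemma for products of $L^2$ one-forms [Gr].

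Our proof is algebraic. We push forward from a deep finite cover a unipotent local system whose cohomology is almost as small as possible. Self-extensions of the resulting local system are almost unobstructed, so its Massey products of bounded length vanish on a large cone. Since simplicial flatness is a *quadratic* condition, Bézout's theorem controls all the longer products at once. This gives the result at a very large multiple of $V_i$. A degeneration of matrix multiplication then brings us back to $V_i$.

We work with complex local systems throughout, and make no claim about the real dimension of the unitary locus.

## § 1. Quadratic systems and their matrix versions.

**(1.1) The defect.** The dimension of a reducible variety means the largest dimension of a component. A *quadratic system* $\mathcal S$ consists of finite-dimensional complex vector spaces $A,B$, a linear map $d:A\to B$ and a bilinear product $A\times A\to B$. No identities are imposed. Let $MC(\mathcal S)\subset A$ be the scheme given by $dx+x\cdot x=0$. Its tangent space at $0$ is $T=\ker d$, and we put

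$$\mathrm{def}(\mathcal S)=\dim T-\dim_0 MC(\mathcal S).$$

Tensoring $A$ and $B$ with the matrix algebra $\mathrm{Mat}_m$ gives a new quadratic system $\mathcal S[m]$.

We will often use the following consequence of Krull's theorem. If a cone, or a formal germ at $0$, has codimension $c$ in a vector space, then its intersection with a linear subspace has codimension at most $c$ in that subspace.

**(1.2) Massey products.** We recall the Kuranishi construction. Choose decompositions $A=T\oplus K$ and $B=dK\oplus B'$. Let $\mathrm{pr}:B\to B'$ be the projection. Let $\eta:B\to K$ invert $d$ on $dK$ and kill $B'$, so that $d\eta+\mathrm{pr}=1$. Define multilinear maps on $T$ by $x_1(t)=t$ and, for $j\ge2$,

$$s_j(t_1,\dots,t_j)=\sum_{a=1}^{j-1}x_a(t_1,\dots,t_a)\cdot x_{j-a}(t_{a+1},\dots,t_j),\qquad x_j=-\eta s_j,\quad \kappa_j=\mathrm{pr}\,s_j.\tag{1.2.1}$$

For $x=t+k\in T\oplus K$ put $u=k+\eta(x\cdot x)$. Then $(t,u)$ are formal coordinates at $0$, and $dx+x\cdot x=du+\mathrm{pr}(x\cdot x)$. The equation $u=0$ is solved by $x=\sum_j x_j(t,\dots,t)$. Hence the formal germ of $MC(\mathcal S)$ is given by

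$$u=0,\qquad \kappa(t):=\sum_{j\ge2}\kappa_j(t,\dots,t)=0.\tag{1.2.2}$$

Consider the cone

$$G_J(\mathcal S)=\{(t_1,\dots,t_J)\in T^J:\ \kappa_{b-a+1}(t_a,\dots,t_b)=0\ \text{ for all } 1\le a<b\le J\},$$

and let $\gamma_J(\mathcal S)$ be its codimension in $T^J$. For $\mathcal S[m]$ we always use the chosen decompositions tensored with $\mathrm{Mat}_m$. Then

$$\kappa_j(t_1\otimes\alpha_1,\dots,t_j\otimes\alpha_j)=\kappa_j(t_1,\dots,t_j)\otimes\alpha_1\cdots\alpha_j.\tag{1.2.3}$$

**(1.3) From finite order to all orders.**

**(1.3.1) Proposition.** *For every $J\ge2$ we have $\ \mathrm{def}(\mathcal S)\le\gamma_J(\mathcal S)+\dfrac{\dim A}{\log_2J}$.*

*Proof:* Let $Y\subset T$ be the intersection of $G_J$ with the diagonal. It is a cone of codimension at most $\gamma_J$, on which $\kappa_j(t,\dots,t)=0$ for $2\le j\le J$.

By (1.2.2) there is a linear subspace $T_0\subset T$ of dimension $\mathrm{def}(\mathcal S)$ such that $0$ is an isolated point of $MC(\mathcal S)\cap A_0$, where $A_0=T_0\oplus K$. Put $n=\dim A_0$ and $e=\dim(Y\cap T_0)$. Then $e\ge\mathrm{def}(\mathcal S)-\gamma_J$, so it suffices to prove $J^e\le2^n$.

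Let $(\mathcal O,\mathfrak m)$ be the completed local ring of $A_0$ at $0$. Take $n$ general linear combinations $f_1,\dots,f_n$ of the components of $dx+x\cdot x$. They generate an $\mathfrak m$-primary ideal $I$. They are polynomials of degree at most 2, so Bézout's inequality [Fu, §12.3] gives $\dim\mathcal O/I\le2^n$. Each $I^a/I^{a+1}$ is generated over $\mathcal O/I$ by the monomials of degree $a$ in the $f_i$. Therefore

$$\dim\mathcal O/I^r\le2^n\binom{r+n-1}{n}.\tag{1.3.2}$$

Now use the formal coordinates $(t,u)$, $t\in T_0$. Let $\mathfrak p$ be the ideal of the cone $(Y\cap T_0)\times\{0\}$. It is homogeneous in these coordinates, and $I\subset\mathfrak b:=\mathfrak p+\mathfrak m^J$ by (1.2.2). Make a linear change of $(t,u)$ to coordinates $(y,w)$ such that $y=(y_1,\dots,y_e)$ are algebraically independent on this cone. We claim that the monomials

$$y^\beta w^\alpha,\qquad |\alpha|+|\beta|/J<r,$$

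are linearly independent modulo $\mathfrak b^r$.

Suppose that a nonzero combination $F=\sum c_\alpha(y)w^\alpha$ of them lies in $\mathfrak b^r$. Choose $\alpha$ with $c_\alpha\neq0$ and $|\alpha|$ maximal. A derivation maps $\mathfrak b^a$ into $\mathfrak b^{a-1}$, so

$$\alpha!\,c_\alpha(y)=\partial_w^\alpha F\in\mathfrak b^{r-|\alpha|}\subset\mathfrak p+\mathfrak m^{J(r-|\alpha|)}.$$

But $\deg c_\alpha<J(r-|\alpha|)$ and $\mathfrak p$ is homogeneous. Hence $c_\alpha\in\mathfrak p$, contrary to the choice of $y$. This proves the claim.

The number of our monomials is at least the volume $J^er^n/n!$ of the corresponding simplex. Comparing with (1.3.2) and letting $r\to\infty$, we get $J^e\le2^n$. ∎

**(1.4) Extensions.** The next statement is an approximate, noncommutative relative of the $T^1$-lifting principle [Ran]. For a strictly upper triangular matrix $\xi\in MC(\mathcal S[j])$, let $Z_\xi$ be the space of columns $y\in A^j$ such that $dy+\xi\cdot y=0$.

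**(1.4.1) Proposition.** *Let $c\ge0$. Suppose that $\dim Z_\xi\ge j(\dim T-c)$ for all $j$ and all such $\xi$. Then $\gamma_J(\mathcal S)\le J^2c$ for all $J$.*

*Proof:* We have $G_1=T$. The fibers of $G_j\to G_{j-1}$ are linear subspaces of $T$, and it is enough to show that each has codimension at most $jc$.

Given $(t_1,\dots,t_{j-1})\in G_{j-1}$, put $\xi_{ab}=x_{b-a}(t_a,\dots,t_{b-1})$ for $1\le a<b\le j$. By (1.2.1), the entries of $d\xi+\xi\cdot\xi$ above the diagonal are the $dt_a$ and the $\kappa_{b-a}(t_a,\dots,t_{b-1})$. They all vanish, so $\xi\in MC(\mathcal S[j])$.

For $y\in Z_\xi$ let $y'_a$ be the $T$-component of $y_a$. Applying $\eta$ and $\mathrm{pr}$ to the equation for $y$ gives

$$y_a=y_a'-\eta\sum_{b>a}\xi_{ab}\cdot y_b,\qquad \mathrm{pr}\sum_{b>a}\xi_{ab}\cdot y_b=0.$$

By the first formula, $y\mapsto y'$ embeds $Z_\xi$ into $T^j$, with image of codimension at most $jc$. So the vectors $t_j$ for which $(0,\dots,0,t_j)$ lies in the image form a subspace of codimension at most $jc$ in $T$. For such $t_j$, descending induction gives $y_a=x_{j-a+1}(t_a,\dots,t_j)$. The second formula now says that $(t_1,\dots,t_j)\in G_j$. ∎

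**(1.5) From matrices to scalars.** The degeneration used below goes back to Strassen [St]; see [VC] for products of several matrices. Its use together with the codimension of the zero set of a multilinear map is the idea of geometric rank [KMZ].

**(1.5.1) Proposition.** *If $(J+1)^2$ divides $m$, then $\gamma_J(\mathcal S)\le(J+1)^4\,\mathrm{def}(\mathcal S[m])/m^2$.*

*Proof:* Write $m=(J+1)n$ and $n=(J+1)l$. Divide $m\times m$ matrices into blocks of size $n$. Consider the subspace of those $t\in T\otimes\mathrm{Mat}_m$ whose only nonzero blocks are the blocks $\tau_1,\dots,\tau_J$ just above the diagonal. By (1.2.3), the equation $\kappa(t)=0$ cuts out exactly $G_J(\mathcal S[n])$ in this subspace. Hence

$$\gamma_J(\mathcal S[n])\le\mathrm{def}(\mathcal S[m]).$$

It remains to prove $l^2\gamma_J(\mathcal S)\le\gamma_J(\mathcal S[n])$.

Denote the entries of $\tau_a$ by $\tau_a(i,i')\in T$, where $0\le i,i'<n$. The equations of $G_J(\mathcal S[n])$ are

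$$\sum_{i_a,\dots,i_{b-1}}\kappa_{b-a+1}\bigl(\tau_a(i_{a-1},i_a),\dots,\tau_b(i_{b-1},i_b)\bigr)=0,$$

one for each $a<b$ and each pair $i_{a-1},i_b$. Substitute $\lambda^{(i'-i)^2}\tau_a(i,i')$ for $\tau_a(i,i')$. For $\lambda\ne0$ this gives a family of isomorphic cones. Its limit $G'$ at $\lambda=0$ is a cone of the same dimension.

Fix $0\le u,v<l$ and take the equation with $i_{a-1}=u+(a-1)v$ and $i_b=u+bv$. By the Cauchy–Schwarz inequality, every term is divisible by $\lambda^{(b-a+1)v^2}$. Every term except the one with $i_c=u+cv$ for all $c$ is divisible by a higher power. So on $G'$ we have

$$\bigl(\tau_a(u+(a-1)v,\ u+av)\bigr)_{a=1,\dots,J}\in G_J(\mathcal S).$$

The $l^2$ pairs $(u,v)$ involve disjoint sets of entries. Thus $G'$ has codimension at least $l^2\gamma_J(\mathcal S)$. ∎

## § 2. The moduli space near a regular local system.

**(2.1) Simplicial connections.** Replace $X$ by a homotopy equivalent finite simplicial complex with ordered vertices. Let $D$ be its dimension and $n_k$ the number of its $k$-simplices. As in [Ka], we represent a local system by a flat simplicial connection. This is a collection of matrices $g_{ij}\in GL_N$ on the edges $i<j$, with $g_{ij}g_{jk}=g_{ik}$ on the triangles. Let $\mathrm{Fl}_N$ be the scheme of such connections. A maximal tree gives an isomorphism

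$$\mathrm{Fl}_N\simeq\mathcal{LS}_N\times GL_N^{\,n_0-1}.$$

Closed subsets invariant under the gauge group $GL_N^{n_0}$ correspond to conjugation-invariant closed subsets of $\mathcal{LS}_N$.

For connections $E=(g_{ij})$ and $F=(g'_{ij})$, a $k$-cochain $\phi$ with values in $\mathrm{Hom}(F,E)$ assigns a linear map $F_{i_k}\to E_{i_0}$ to each simplex $i_0<\dots<i_k$. The differential is

$$(d\phi)(i_0,\dots,i_{k+1})=g_{i_0i_1}\phi(i_1,\dots,i_{k+1})+\sum_{a=1}^k(-1)^a\phi(\dots,\widehat{i_a},\dots)-(-1)^k\phi(i_0,\dots,i_k)g'_{i_ki_{k+1}}.$$

Cochains are multiplied by the Alexander–Whitney rule.

For a local system $L$ over any field, let $z_k(L)$ be the dimension of its space of $k$-cocycles. This number is upper semicontinuous in families. It is additive on direct sums and unchanged by pushforward along finite covers. We also have

$$h^k(L)=z_k(L)+z_{k-1}(L)-n_{k-1}\,\mathrm{rk}\,L,\tag{2.1.1}$$

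$$z_k(L)\le z_k(L')+z_k(L/L')\quad\text{for }L'\subset L.\tag{2.1.2}$$

A point $E\in\mathrm{Fl}_N$ defines two quadratic systems. Write $C^k=C^k(X,\mathrm{End}\,E)$.

The system $\mathcal S_E$ has $A=C^1$ and $B=C^2$, with the differential and product just described. The connection $(g_{ij}+x_{ij})$ is flat exactly when $dx+x\cdot x=0$. So $\mathrm{Fl}_N$ is an open neighborhood of $0$ in $MC(\mathcal S_E)$.

The system $\widetilde{\mathcal S}_E$ has $A=C^1\oplus\bigoplus_{k=0}^DC^k$ and $B=C^2\oplus\bigoplus_{k=0}^DC^{k+1}$. Its linear map is $d$ on each summand, and its product is

$$(x,(\phi_k))\cdot(x',(\phi'_k))=\bigl(x\cdot x',\ (x\cdot\phi'_k-(-1)^k\phi_k\cdot x')\bigr).$$

A neighborhood of $0$ in $MC(\widetilde{\mathcal S}_E)$ is the scheme $\widetilde{\mathrm{Fl}}_N$ of flat connections $E'$ equipped with one $\mathrm{End}\,E'$-valued cocycle in each degree. Note that $\mathcal S_E[m]=\mathcal S_{E^{\oplus m}}$ and $\widetilde{\mathcal S}_E[m]=\widetilde{\mathcal S}_{E^{\oplus m}}$.

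**(2.2) Deep covers.** We do not assume from now on that $\Gamma$ is residually finite. Let $\Gamma_\infty$ be the intersection of its subgroups of finite index. Let $b_k$ be the $L^2$-Betti numbers of the corresponding Galois cover $X_\infty\to X$. If $\Gamma$ is residually finite, $X_\infty$ is the universal cover and $b_1=b_1^{(2)}(\Gamma)$. Let $\zeta_k$ be the von Neumann dimension of the space of square-summable $k$-cocycles on $X_\infty$, so that $b_k=\zeta_k+\zeta_{k-1}-n_{k-1}$.

All finite covers below are connected and Galois over $X$. A sequence of covers $X_i\to X$, of degrees $q_i$, is *exhausting* if each element of $\Gamma\setminus\Gamma_\infty$ lies in only finitely many $\pi_1(X_i)$. Lück's theorem [Lü] says that then

$$z_k(X_i,\mathbf C)/q_i\longrightarrow\zeta_k.\tag{2.2.1}$$

We need this for sequences that are not nested, so let us recall why it holds. The operator $d^*d$ on $C^k(X_i)$ is an integer matrix whose norm is bounded by a constant $c>1$. Divide its spectral measure by $q_i$. Each moment of this measure is eventually equal to the corresponding moment on $X_\infty$. The product of the nonzero eigenvalues is at least 1, so the mass of $(0,t)$ is at most $n_k\log c/\log(1/t)$ for $t<1$. Hence the masses at $0$ converge.

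Call a finite cover $X'\to X$ *$\varepsilon$-deep* if

$$|z_k(X'',\mathbf C)/\deg(X''/X)-\zeta_k|\le\varepsilon$$

for all $k$ and all finite covers $X''\to X$ factoring through $X'$. Any sequence of covers dominating an exhausting sequence is exhausting. So (2.2.1) shows that the $X_i$ are $\varepsilon_i$-deep for some positive $\varepsilon_i\to0$.

In (2.3)–(2.5) we fix $\varepsilon>0$ and an $\varepsilon$-deep cover $p:X'\to X$ of degree $q$. Its *regular local system* is $V=p_*\mathbf C$. A local system is *unipotent* if it is an iterated extension of trivial ones.

**(2.3) Lemma.** *Every unipotent local system $U$ on $X'$ satisfies $z_k(U)\ge(\zeta_k-\varepsilon)\,q\,\mathrm{rk}\,U$.*

*Proof:* We use the familiar monotonicity of cohomology in covers of prime power degree, cf. [BLLS]. Represent $U$ by unitriangular matrices. Consider the subring of $\mathbf C$ generated by their entries and by the inverse of a nonzero minor of maximal size of $d:C^k\to C^{k+1}$. Reduce modulo a maximal ideal. We get a unipotent local system $\bar U$ over a finite field $\mathbf F$, of some characteristic $\ell$, with $z_k(\bar U)=z_k(U)$.

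The monodromy of $\bar U$ is an $\ell$-group. Intersecting the $\Gamma$-conjugates of its kernel gives a cover $r:X''\to X'$ which trivializes $\bar U$ and is Galois over $X$. Its group $P$ over $X'$ is an $\ell$-group. Hence $r_*\mathbf F$ is an iterated extension of $|P|$ trivial local systems of rank one. Also $\bar U\otimes r_*\mathbf F\simeq(r_*\mathbf F)^{\oplus\mathrm{rk}\,U}$. By (2.1.2),

$$|P|\,z_k(\bar U)\ \ge\ \mathrm{rk}\,U\cdot z_k(X'',\mathbf F)\ \ge\ \mathrm{rk}\,U\cdot z_k(X'',\mathbf C)\ \ge\ \mathrm{rk}\,U\cdot(\zeta_k-\varepsilon)\,q\,|P|.\qquad∎$$

The point of the next statement is that $\delta$ may be taken as small as we like after the cover has been chosen.

**(2.4) Proposition.** *Let $\delta>0$ and $m_0\ge1$. There is a unipotent local system $U$ on $X'$, of rank $m$ divisible by $m_0$, such that $W=p_*U$ and its rank $M=qm$ have the following properties for all $k$.*

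*(a) $z_k(\mathrm{End}\,W)\ge(\zeta_k-\varepsilon)M^2$.*

*(b) If $L$ is an iterated extension of $j$ copies of $\mathrm{End}\,W$, then $z_k(L)\ge j\,(z_k(\mathrm{End}\,W)-\delta M^2)$.*

*Proof:* Let $\nu_k$ be the infimum of $z_k(F)/\mathrm{rk}\,F$ over all nonzero unipotent $F$ on $X'$. Lemma 2.3 gives $\nu_k\ge(\zeta_k-\varepsilon)q$. The inequality

$$z_k(F)\le(\nu_k+\delta)\,\mathrm{rk}\,F\tag{2.4.1}$$

is preserved by direct sums and by deck transformations. By (2.1.2) it is also preserved by tensoring with any unipotent local system. For each $k$ choose a unipotent $U_k\neq0$ satisfying it, and put $U=U_0\otimes\dots\otimes U_D\otimes\mathbf C^{m_0}$. Then $U$ satisfies (2.4.1) for all $k$.

The pullback $p^*W$ is the sum of the translates of $U$ by deck transformations. So $p^*\mathrm{End}\,W=p^*W\otimes p^*W^\vee$ is unipotent and satisfies (2.4.1) for all $k$.

(a) We have $\mathrm{End}\,W=p_*(U\otimes p^*W^\vee)$. Hence $z_k(\mathrm{End}\,W)\ge\nu_k\,mM\ge(\zeta_k-\varepsilon)M^2$.

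(b) For any local system $F$ on $X$ we have $F\otimes V=p_*p^*F$. Since $p^*L$ is unipotent, this gives

$$z_k(L\otimes V)\ \ge\ j\nu_kM^2\ \ge\ j\,\bigl(z_k(\mathrm{End}\,W\otimes V)-\delta M^2\bigr).$$

Write $V=\mathbf C\oplus V_0$. By (2.1.2), $z_k(L\otimes V_0)\le j\,z_k(\mathrm{End}\,W\otimes V_0)$. Subtracting this from the previous inequality gives (b). ∎

**(2.5) Proposition.** *For every $m_0\ge1$ there is a positive multiple $m$ of $m_0$ such that*

$$\mathrm{def}(\widetilde{\mathcal S}_{V^{\oplus m}})\le3(D+2)\,\varepsilon\,(qm)^2.$$

*Proof:* Choose $J\ge2$ with $n_1/\log_2J\le\varepsilon/2$, and put $\delta=\varepsilon/(2J^2)$. Take $U,W,m,M$ as in Proposition 2.4.

A strictly upper triangular $\xi\in MC(\mathcal S_W[j])$ defines an iterated extension $W_\xi$ of $j$ copies of $W$. The space $Z_\xi$ consists of the 1-cocycles with values in $\mathrm{Hom}(W,W_\xi)$. By 2.4(b), Proposition 1.4.1 applies with $c=\delta M^2$. Together with Proposition 1.3.1 it gives $\mathrm{def}(\mathcal S_W)\le\varepsilon M^2$. By 2.4(a), some irreducible component $Y\subset\mathrm{Fl}_M$ through $W$ has

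$$\dim Y\ge(\zeta_1-2\varepsilon)M^2.$$

Let $Y^\circ\subset Y$ be the dense open set on which all the numbers $z_k(\mathrm{End}\,E)$ take their minimal values $z_k^\circ$. Choose a formal arc $E_t$ in $Y$ with $E_0=W$ and with generic point in $Y^\circ$. Then $L_j=\mathrm{End}\,E_t\bmod t^j$, viewed over $\mathbf C$, is an iterated extension of $j$ copies of $\mathrm{End}\,W$. The Smith normal form of $d$ over $\mathbf C[[t]]$ shows that $z_k(L_j)=jz_k^\circ+O(1)$. Letting $j\to\infty$ in 2.4(b), we find

$$z_k^\circ\ge(\zeta_k-2\varepsilon)M^2.$$

Conjugation by diagonal matrices degenerates $U$ to the trivial local system, and hence $W$ to $V^{\oplus m}$. As $Y$ is closed and gauge invariant, it contains $V^{\oplus m}$.

The part of $\widetilde{\mathrm{Fl}}_M$ over $Y^\circ$ is a vector bundle. Its closure is irreducible and contains $(V^{\oplus m},0)$. Its dimension is

$$\dim Y+\sum_kz_k^\circ\ \ge\ \Bigl(\zeta_1+\sum_k\zeta_k-2(D+2)\varepsilon\Bigr)M^2.$$

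On the other hand $\mathrm{End}\,V\simeq V^{\oplus q}$, so $z_k(\mathrm{End}\,V^{\oplus m})\le(\zeta_k+\varepsilon)M^2$. The tangent space of $\widetilde{\mathrm{Fl}}_M$ at $(V^{\oplus m},0)$ thus has dimension at most $(\zeta_1+\sum_k\zeta_k+(D+2)\varepsilon)M^2$. Subtracting gives the assertion. ∎

**(2.6) Theorem.** *Let $X_i\to X$ be an exhausting sequence of covers. Let $V_i$ be the direct sum of any number $a_i\ge1$ of copies of the regular local system of $X_i$, and let $N_i=a_iq_i$ be its rank. There are irreducible closed conjugation-invariant subvarieties $Z_i\subset\mathcal{LS}_{N_i}$ containing $V_i$ such that:*

*(a) $\dim Z_i=\dim T_{V_i}\mathcal{LS}_{N_i}-o(N_i^2)=(1-b_0+b_1+o(1))N_i^2$.*

*(b) For all $k$, uniformly for $E$ in a Zariski neighborhood of $V_i$ in $Z_i$,*

$$\dim H^k(X,\mathrm{End}\,E)=(b_k+o(1))N_i^2.$$

*Proof:* Fix $J\ge2$. Apply Proposition 2.5 to $X_i$ with $m_0=a_i(J+1)^2$. We get a multiple $m'$ of $(J+1)^2$ such that

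$$\mathrm{def}(\widetilde{\mathcal S}_{V_i}[m'])\le3(D+2)\,\varepsilon_i\,N_i^2\,m'^2.$$

Put $e_i=\mathrm{def}(\widetilde{\mathcal S}_{V_i})$. Propositions 1.5.1 and 1.3.1 give

$$\frac{e_i}{N_i^2}\ \le\ 3(D+2)(J+1)^4\varepsilon_i+\frac{n_1+\sum_kn_k}{\log_2J}.$$

Letting first $i$ and then $J$ tend to infinity, we see that $e_i=o(N_i^2)$.

Take an irreducible component of $\widetilde{\mathrm{Fl}}_{N_i}$ of largest dimension among those through $(V_i,0)$. It is gauge invariant. Let $Y_i$ be the closure of its projection to $\mathrm{Fl}_{N_i}$, and let $z_k^\circ$ be the generic value of $z_k(\mathrm{End}\,E)$ on $Y_i$. Counting dimensions gives

$$\dim Y_i+\sum_kz_k^\circ\ \ge\ z_1(\mathrm{End}\,V_i)+\sum_kz_k(\mathrm{End}\,V_i)-e_i.$$

Since $V_i\in Y_i$, each term on the left is at most the corresponding term on the right. So each falls short of it by at most $e_i$. For $E\in Y_i$ near $V_i$ we have $z_k^\circ\le z_k(\mathrm{End}\,E)\le z_k(\mathrm{End}\,V_i)$. Finally, $z_k(\mathrm{End}\,V_i)/N_i^2\to\zeta_k$ by (2.2.1). Let $Z_i\subset\mathcal{LS}_{N_i}$ correspond to $Y_i$. Then (a) and (b) follow from (2.1.1). ∎

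For $k\ge1$, the $k$-th cohomology of the tangent complex of the derived moduli space is $H^{k+1}(X,\mathrm{End}\,E)$ [Ka, Theorem 2.3]. Part (b) thus says that, to leading order, this cohomology does not jump along $Z_i$ near $V_i$.

## § 3. Character varieties.

**(3.1) Passing to the quotient.** For a closed invariant subset $Z\subset\mathcal{LS}_N$, let $\bar Z$ be its image in $\mathcal M_N$. The quotient map can have large fibers, so an argument is needed to compare the dimensions.

**(3.1.1) Lemma.** *(a) Let $H$ be a reductive group, possibly disconnected, with Lie algebra $\mathfrak h$. Let $\rho:\Gamma\to H$ have closed orbit. Then $\mathrm{Hom}(\Gamma,H)/\!/H$ has dimension at most $h^1(\mathfrak h)$ at $[\rho]$, where $\Gamma$ acts on $\mathfrak h$ through $\rho$.*

*(b) Let $Z\subset\mathcal{LS}_N$ be irreducible, closed and invariant. Let $V\in Z$ have finite monodromy, and put $e=\dim T_V\mathcal{LS}_N-\dim Z$. Then*

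$$\dim\bar Z\ge h^1(\mathrm{End}\,V)-h^0(\mathrm{End}\,V)-2e.$$

*Proof:* Write $c(\cdot)=\dim Z^1(\Gamma,\cdot)$ for the dimension of the space of group cocycles.

(a) A component of the quotient through $[\rho]$ is the image of a component of $\mathrm{Hom}(\Gamma,H)$ through a conjugate of $\rho$. The latter has dimension at most $c(\mathfrak h)$. Its generic orbits have dimension at least that of the orbit of $\rho$, which is $\dim B^1(\Gamma,\mathfrak h)$.

(b) Every representation is conjugate to a block triangular one with irreducible diagonal blocks. So there are a standard parabolic $P$ and an irreducible component $Y$ of $Z\cap\mathrm{Hom}(\Gamma,P)$ such that $GL_N\cdot Y$ is dense in $Z$ and the generic point of $Y$ has irreducible diagonal blocks. Let $P_0$ be the block diagonal subgroup, and let $\mathfrak{gl}_N=\mathfrak n^-\oplus\mathfrak l\oplus\mathfrak n$ be the block decomposition.

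The set $Y$ is closed and $P$-stable, and $GL_N/P$ is complete. Hence $GL_N\cdot Y=Z$ and

$$\dim Z\le\dim Y+\dim\mathfrak n.$$

In particular $Y$ contains a conjugate of $V$. It also contains the block diagonal part of this conjugate, which is again isomorphic to $V$ by semisimplicity. So we may assume that $V\in Y$ is block diagonal.

As the monodromy is finite, the $\Gamma$-module $\mathfrak n^-=\mathfrak n^\vee$ is the complex conjugate of $\mathfrak n$. Thus $c(\mathfrak n^-)=c(\mathfrak n)$. From $\dim Y\le c(\mathfrak l)+c(\mathfrak n)$ and $\dim Z=c(\mathfrak{gl}_N)-e$ we now get

$$c(\mathfrak n)\le\dim\mathfrak n+e.$$

The fiber of $Y\to\mathrm{Hom}(\Gamma,P_0)$ has dimension at most $c(\mathfrak n)$ at $V$. So the image of this map has dimension at least $\dim Z-2\dim\mathfrak n-e$. Where the blocks are irreducible, the fibers of the map from this image to $\mathcal M_N$ lie in finite unions of $P_0$-orbits. Therefore

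$$\dim\bar Z\ge\dim Z-2\dim\mathfrak n-\dim\mathfrak l-e=\dim Z-N^2-e.$$

It remains to substitute $\dim Z=N^2-h^0+h^1-e$. ∎

**(3.2) Theorem.** *In the situation of Theorem 2.6,*

$$\lim_{i\to\infty}\frac{\dim\bar Z_i}{N_i^2}=\lim_{i\to\infty}\frac{\dim_{[V_i]}\mathcal M_{N_i}}{N_i^2}=b_1.$$

*Proof:* By Lemma 3.1.1(a), both dimensions are at most $h^1(\mathrm{End}\,V_i)=(b_1+o(1))N_i^2$. If $\Gamma/\Gamma_\infty$ is finite, then $\Gamma_\infty$ has no proper subgroup of finite index. In that case $b_1=0$ and we are done. Otherwise $q_i\to\infty$, so $h^0(\mathrm{End}\,V_i)=N_i^2/q_i=o(N_i^2)$. The lower bound then follows from Theorem 2.6(a) and Lemma 3.1.1(b). ∎

**(3.3) Corollary.** *We have $\dim\mathcal M_N\ge(b_1-o(1))N^2$ as $N\to\infty$ through all integers. In particular, for a finitely presented residually finite group this holds with $b_1=b_1^{(2)}(\Gamma)$.*

*Proof:* Fix an exhausting sequence. For large $N$ choose $i(N)\to\infty$ so slowly that $q_{i(N)}\le\sqrt N$. Apply Theorem 3.2 to the covers $X_{i(N)}$, with $\lfloor N/q_{i(N)}\rfloor$ copies of the regular local system. The resulting rank $N'$ lies between $N-\sqrt N$ and $N$. Adding a trivial summand gives an injective map $\mathcal M_{N'}\to\mathcal M_N$. ∎

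The next theorem shows that the families obtained are far from being induced, or built from local systems of much smaller rank.

**(3.4) Theorem.** *Suppose that $\Gamma$ is residually finite, has no nontrivial finite normal subgroup, and has $b_1>0$. For large $i$, the Zariski closure of the monodromy of a very general point of $\bar Z_i$ contains a conjugate of the standard subgroup $SL_{r_i}\subset GL_{N_i}$, where $r_i/N_i\to1$.*

*Proof:* The elements of $\Gamma$ with finite conjugacy class form an amenable normal subgroup. Since $b_1>0$, this subgroup is finite [CG], hence trivial. Let $Q_i$ be the Galois group of $X_i$. For $g\neq1$, the size $\omega_i(g)$ of the conjugacy class of $g$ in $Q_i$ therefore tends to infinity.

We first show that any submodules $\mathfrak h_i\subset\mathrm{End}\,V_i$ satisfy

$$h^1(\mathfrak h_i)\le b_1\dim\mathfrak h_i+o(N_i^2).\tag{3.4.1}$$

Let $\Delta$ be the Laplacian in degree 1, viewed as a matrix over $\mathbf Z\Gamma$. In every unitary representation its spectrum lies in a fixed interval $[0,c]$. Write the sum of the diagonal entries of $(1-\Delta/c)^s$ as $\sum_g\alpha_gg$. Given $\varepsilon>0$, we can fix $s$ so large that $\alpha_1\le b_1+\varepsilon$. Taking the trace in $\mathfrak h_i$ gives

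$$h^1(\mathfrak h_i)\le\sum_g\alpha_g\,\chi_{\mathfrak h_i}(g).$$

The module $\mathrm{End}\,V_i$ consists of $N_i^2/q_i$ copies of the regular representation of $Q_i$. The Cauchy–Schwarz inequality and the orthogonality relations give

$$|\chi_{\mathfrak h_i}(g)|\le\frac{N_i^2}{q_i}\sum_{\chi\in\mathrm{Irr}\,Q_i}\chi(1)\,|\chi(g)|\le N_i^2\,\omega_i(g)^{-1/2}.$$

Only finitely many $\alpha_g$ are nonzero, so (3.4.1) follows.

We use three facts about reductive subgroups $H\subset GL_N$, not necessarily connected.

- They fall into countably many conjugacy classes, as do the compact subgroups of $U(N)$.
- The map $\mathrm{Hom}(\Gamma,H)/\!/H\to\mathcal M_N$ is finite [Vi]. In particular its image $\mathcal M_H$ is closed.
- A homomorphism to $H$ has closed orbit exactly when the Zariski closure of its image is reductive [Ri].

Let $H_i$ be a minimal reductive subgroup with $\bar Z_i\subset\mathcal M_{H_i}$. Outside countably many proper closed subsets, the points of $\bar Z_i$ have monodromy with Zariski closure conjugate to $H_i$.

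Some irreducible closed subset of $\mathrm{Hom}(\Gamma,H_i)/\!/H_i$ maps onto $\bar Z_i$. It contains a closed orbit over $[V_i]$. This orbit consists of semisimple representations, which are therefore isomorphic to $V_i$. Lemma 3.1.1(a) gives $\dim\bar Z_i\le h^1(\mathfrak h_i)$, where $\mathfrak h_i=\mathrm{Lie}\,H_i$ is a submodule of $\mathrm{End}\,V_i$. By Theorem 3.2 and (3.4.1),

$$\dim H_i=(1-o(1))N_i^2.$$

Let $r_i$ be the largest dimension of an irreducible $\mathfrak h_i$-summand of $\mathbf C^{N_i}$. Then $\dim H_i\le r_iN_i$, so $r_i/N_i\to1$. The image of $\mathfrak h_i$ in $\mathfrak{gl}_{r_i}$ has dimension at least $\dim H_i-(N_i-r_i)^2=(1-o(1))r_i^2$. A proper irreducible subalgebra of $\mathfrak{sl}_r$ has dimension at most $r(r+1)/2$, by the classification [Dy]. So for large $i$ the image contains $\mathfrak{sl}_{r_i}$. The corresponding simple ideal of $\mathfrak h_i$ acts trivially on the other summands, because $N_i-r_i<r_i$. ∎

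**(3.5) The role of the hypotheses.** (a) Finite presentation is necessary. There are finitely generated residually finite $p$-groups with $b_1^{(2)}>0$ [LO]. All their finite-dimensional complex representations have finite image and no first cohomology. So $\dim\mathcal M_N=0$ for every $N$.

(b) The covers must be exhausting. Let $X$ be the wedge of a 2-torus and a circle, and let $V$ be the regular local system of the $N$-fold cover unwinding the circle. Then $h^1(\mathrm{End}\,V)=2N^2+N$, while $\dim\mathcal M_N=N^2+N+1$.

(c) The constant in Corollary 3.3 is attained for free groups and for orientable surface groups of genus at least 2. In general, components away from the $[V_i]$ can be larger. For example, $F_2\times\mathbf Z$ has $b_1^{(2)}=0$ and $\dim\mathcal M_N>N^2$.
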